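\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Sharp fixed-time estimates for wave groups]{Sharp fixed-time estimates for wave groups:\\ rough coefficients and smooth boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a uniformly elliptic operator in divergence form on $\R^n$, $n\geq2$, with real symmetric $C^{1,1}$ coefficients. We prove that $(I+L)^{-(n-1)/4}e^{it\sqrt L}$ maps the Hardy space into $L^1$, and hence that
$$
\big\|(I+L)^{-s/2}e^{it\sqrt L}f\big\|_p\leq C\|f\|_p,\qquad s=(n-1)\Big|\frac12-\frac1p\Big|,
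$$
for all $1<p<\infty$. The full range of $p$ was known for $n\leq 3$. We also show that this estimate of Miyachi, Peral and Seeger--Sogge--Stein does not extend to domains with boundary. For the Dirichlet Laplacian on a certain bounded $C^\infty$ domain it fails, at arbitrarily small times, for every $s<n|1/2-1/p|$. The same happens on $\R^n$ for a metric which is $C^r$ for all $r<2$. In both classes, therefore, the exponent which follows from heat kernel bounds alone is optimal.
\end{abstract}

\maketitle

\section{Introduction}

For $L=-\Delta$ on $\R^n$, $n\geq 2$, solutions of the wave equation $\partial_t^2u+Lu=0$ are expressed through the unitary group $e^{it\sqrt L}$. On $L^p$ with $p\neq2$ this group loses derivatives. Peral \cite{P} and Miyachi \cite{M} proved that, for $t\neq 0$ and $1<p<\infty$, the estimate
\begin{equation}\label{main}
\big\|(I+L)^{-s/2}e^{it\sqrt L}f\big\|_p\leq C\|f\|_p
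\end{equation}
holds if and only if $s\geq(n-1)|1/2-1/p|$. For $p=1$ there is a substitute on the Hardy space $H^1$. Seeger, Sogge and Stein \cite{SSS} extended these bounds to Fourier integral operators, and so to smooth closed manifolds.

The inequality \eqref{main} makes sense for any non-negative self-adjoint operator. If the heat kernel has a Gaussian upper bound and the underlying space is doubling of dimension $n$, then \eqref{main} holds for
\begin{equation}\label{general}
s\geq n\Big|\frac12-\frac1p\Big|,\qquad 1<p<\infty .
\end{equation}
Above the endpoint this follows from spectral multiplier theorems \cite{DOS}. Chen, Duong, Li and Yan \cite{CDLY} obtained the corresponding endpoint for the Schr\"odinger group $e^{itL}$ on Hardy spaces from off-diagonal $L^2$ estimates. Bui, D'Ancona and Duong \cite{BDD} then treated fractional powers of $L$, including $\sqrt L$.

Which of the two exponents is correct when the theory of \cite{SSS} does not apply? There are two basic cases.

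The first is that of rough coefficients. Smith \cite{S} constructed a parametrix for $C^{1,1}$ coefficients. For such coefficients Hassell and Rozendaal \cite{HR} obtained the Euclidean exponent when $(n-1)|1/2-1/p|<1$, which covers all $1<p<\infty$ only if $n\leq3$. Frey and Portal \cite{FP} obtained it for Lipschitz coefficients with a special structure. See \cite{RS} for recent work on local smoothing. Below $C^{1,1}$, Strichartz estimates lose derivatives, by an amount which tends to zero as the H\"older exponent tends to $2$ \cite{T,ST}.

The second case is that of a boundary. Smith and Sogge \cite{SS} obtained the Euclidean exponent outside strictly convex obstacles. Inside convex domains the dispersive estimate is weaker than in $\R^n$ \cite{ILP}. To our knowledge, it has not been decided whether the Euclidean exponent in \eqref{main} is valid on general smooth domains.

We determine the optimal exponent in both cases. Let
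\begin{equation}\label{L}
Lf=-\rho^{-1}\partial_i(\rho g^{ij}\partial_jf)\quad\text{on }L^2(\R^n,\rho\,dx),\qquad \Lambda^{-1}\leq\rho\leq\Lambda,\quad \Lambda^{-1}I\leq(g^{ij})\leq\Lambda I,
\end{equation}
where $(g^{ij})$ is real and symmetric and repeated indices are summed. This includes Laplace--Beltrami operators. Put $H^1_\rho=\{f:\rho f\in H^1(\R^n)\}$.

\begin{thm}\label{th1}
Let $n\geq2$ and let $L$ be as in \eqref{L}, with $g^{ij},\rho\in W^{2,\infty}(\R^n)$ of norm at most $\Lambda$. For every $t_*\geq 1$ there is $C=C(n,\Lambda,t_*)$ such that
$$
\big\|(I+L)^{-(n-1)/4}e^{it\sqrt L}f\big\|_1\leq C\|f\|_{H^1_\rho},\qquad |t|\leq t_*.
$$
Moreover, for every $1<p<\infty$, \eqref{main} holds with $s=(n-1)|1/2-1/p|$, uniformly for $|t|\leq t_*$.
\end{thm}

\begin{thm}\label{th2}
Let $n\geq2$. There exist
\begin{itemize}
\item[(a)] a bounded domain $\Omega\subset\R^n$ with $C^\infty$ boundary, with Dirichlet Laplacian $L$, and
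\item[(b)] a uniformly elliptic metric on $\R^n$ whose $C^r(\R^n)$ norm is finite for every $r<2$, with Laplace--Beltrami operator $L$,
\end{itemize}
such that, in each case, \eqref{main} fails whenever $0<|t|\leq1$, $1\leq p\leq\infty$, $p\neq2$ and $s<n|1/2-1/p|$.
\end{thm}

\begin{rem}
(i) For the operators of Theorem \ref{th2} and $0<|t|\leq1$, the range \eqref{general} is thus exact. In the H\"older scale, the optimal loss jumps from $(n-1)|1/2-1/p|$ to $n|1/2-1/p|$ immediately below $C^{1,1}$. Our domain is not convex, and we make no claim about strictly convex domains.

(ii) In Theorem \ref{th1}, $\|(I+L)^{s/2}f\|_p$ is equivalent to the usual Bessel potential norm when $0\leq s\leq2$. For larger $s$ the theorem is a statement about the Sobolev spaces of $L$.

(iii) The proof of Theorem \ref{th1} follows the scheme of \cite{CDLY}. One proves off-diagonal $L^2$ bounds for the spectrally localized group, passes to $L^1$ by the Cauchy--Schwarz inequality, and sums over frequencies on each atom. No pointwise bound for the propagator is required. In \cite{CDLY} the bounds are relative to balls, whose volume produces the factor $n$. We prove them relative to plates of size $\delta^2\times\delta\times\dots\times\delta$.

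At frequency $h^{-1}$, the plates with $\delta=\sqrt h$ and the exceptional set come from \cite{SSS}. Smoothing the coefficients at a frequency tied to $h$ is the device of \cite{S,T}, and our commutator argument is of the kind used for test modules in \cite{HMV}. The new step is to use all $\delta\in[\sqrt h,1]$. The part of the coefficients at frequency $\delta/h$ changes the wave by a relative amount $h/\delta^2$. This change lives on plates of total volume $\delta^2$, so it costs only $h/\delta$ in $L^1$.

(iv) Theorem \ref{th2} shows that the Cauchy--Schwarz inequality on balls can be almost an equality. We make a wave issued from a point fill a set of nearly unit volume, by reflecting it in finitely many rippled mirrors. The geometric optics is modelled on Ikawa's construction for several convex obstacles \cite{I}. The overlap of the resulting fronts is controlled by C\'ordoba's $L^2$ argument \cite{C}.
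\end{rem}

Section 2 contains preliminaries on the Hardy space and on spectral multipliers. The off-diagonal bounds are established in Section 3 and used in Section 4 to prove Theorem \ref{th1}. Section 5, which can be read independently, proves Theorem \ref{th2}.

\section{Notation and preliminaries}

In Sections 2--4, $L$ and $t_*$ are as in Theorem \ref{th1}. Then $L=-g^{ij}\partial_i\partial_j-b^j\partial_j$ with $b$ bounded and Lipschitz. For $y\in\R^n$ put
$$
L_y=-g^{ij}(y)\partial_i\partial_j,\qquad |\xi|_y^2=g^{ij}(y)\xi_i\xi_j,\qquad \Sigma_y=\{\xi:|\xi|_y=1\}.
$$
Kernels are taken with respect to Lebesgue measure. The letter $\phi$ denotes a smooth function supported in $[1/2,2]$, and $K_{h,t}(x,y)$ is the kernel of $\phi(h\sqrt L)e^{-it\sqrt L}$. Implicit constants may depend on $n,\Lambda,t_*$ and on the number of derivatives taken. They depend on $\phi$ only through a factor $\|\phi\|_{C^k}$.

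\subsection{The Hardy space}
An atom of $H^1_\rho$ is a function $a$ supported in a ball $B(y_0,r)$, with $\|a\|_2\leq r^{-n/2}$ and $\int a\rho=0$. The heat kernel satisfies
$$
0\leq p_t(x,y)\lesssim t^{-n/2}e^{-c|x-y|^2/t},
$$
and $p_t(x,y)/\rho(y)$ is symmetric and satisfies the corresponding H\"older estimate \cite{SC}. Hence there is $\epsilon_0>0$ such that
\begin{equation}\label{atom}
\|e^{-h^2L}a\|_1\lesssim(r/h)^{\epsilon_0},\qquad h\geq r.
\end{equation}
The operator $\cos(\sigma\sqrt L)$ enlarges supports by at most $\sqrt\Lambda|\sigma|$. By the Phragm\'en--Lindel\"of theorem, this is an equivalent form of the Davies--Gaffney estimate \cite{CS}.

\subsection{Spectral multipliers}
As in \cite{CDLY,DOS}, we factor out the heat semigroup and use Fourier inversion.

\begin{lemma}\label{far}
For $h>0$ we have $\|K_{h,t}(\cdot,y)\|_2\lesssim h^{-n/2}$, and
$$
\int_{|x-y|\geq d}|K_{h,t}(x,y)|\,dx\lesssim h/d\qquad\text{if } d\geq\max(h,4\sqrt\Lambda|t|).
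$$
In particular $\phi(h\sqrt L)$ is bounded on $L^1$, uniformly in $h$.
\end{lemma}

\begin{proof}
We have $K_{h,t}(\cdot,y)=F(\sqrt L)p_{h^2}(\cdot,y)$ with $F(\tau)=\phi(h|\tau|)e^{h^2\tau^2-it|\tau|}$. This gives the first bound. Next,
$$
F(\sqrt L)=\frac1{2\pi}\int\widehat F(\sigma)\cos(\sigma\sqrt L)\,d\sigma,\qquad |\widehat F(\sigma)|\lesssim h^{-1}\big(1+\big||\sigma|-|t|\big|/h\big)^{-n-2}.
$$
The part of $p_{h^2}(\cdot,y)$ in $B(y,d/2)$ reaches $\{|x-y|\geq d\}$ only if $|\sigma|\geq d/(2\sqrt\Lambda)\geq 2|t|$. The other part has $L^2$ norm $\lesssim h^{-n/2}(h/d)^{n+1}$. So the $L^2$ norm of $K_{h,t}(\cdot,y)$ on $\{|x-y|\geq d\}$ is $\lesssim h^{-n/2}(h/d)^{n+1}$. Now apply the Cauchy--Schwarz inequality on dyadic annuli.
\end{proof}

\begin{lemma}\label{freeze}
Let $h\leq1$, and let $k$ and $k^0$ be the kernels of $\phi(h\sqrt L)$ and $\phi(h\sqrt{L_y})$ with second variable $y$. Then
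$$
\|k-k^0\|_2+h\|\nabla(k-k^0)\|_2\lesssim h^{1-n/2}.
$$
\end{lemma}

\begin{proof}
Let $p^0_t$ be the heat kernel of $L_y$ with pole $y$. Then
$$
p^0_t-p_t(\cdot,y)=\int_0^te^{-(t-\sigma)L}(L-L_y)p^0_\sigma\,d\sigma,\qquad |(L-L_y)p^0_\sigma(x)|\lesssim\sigma^{-(n+1)/2}e^{-c|x-y|^2/\sigma}.
$$
By the Gaussian bound, $\|p^0_{h^2}-p_{h^2}(\cdot,y)\|_2\lesssim h^{1-n/2}$. Plancherel's theorem gives
$$
\|h^2(L-L_y)e^{i\sigma h^2L_y}p^0_{h^2}\|_2\lesssim(1+|\sigma|)h^{1-n/2}.
$$
Duhamel's formula then yields $\|(e^{i\sigma h^2L}-e^{i\sigma h^2L_y})p^0_{h^2}\|_2\lesssim(1+|\sigma|)^2h^{1-n/2}$. Integrating against the Fourier transform of $\phi(\sqrt\tau)e^\tau$, we get the bound for $\|k-k^0\|_2$.

The same bound for the multiplier $\tau^2\phi(\tau)$, together with $\|h^2(L-L_y)k^0\|_2\lesssim h^{1-n/2}$, gives $\|h^2L(k-k^0)\|_2\lesssim h^{1-n/2}$. Pairing with $k-k^0$ gives the gradient bound.
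\end{proof}

\section{Off-diagonal bounds along a ray}

In this section we fix $y\in\R^n$ and
$$
0<h\leq1,\qquad \sqrt h\leq\delta\leq1,\qquad\mu=\delta/h .
$$
Note that $(\mu\delta)^{-1}=h/\delta^2\leq1$. We write $T=\partial_t$, and $\partial$ for any of $T,\partial_1,\dots,\partial_n$. We work in $[-3,t_*]\times B(y,R_0)$, where $R_0=3+4\sqrt\Lambda(t_*+3)$. Let $\cS$ be the class of functions on this set with $|\partial^\alpha c|\lesssim\mu^{|\alpha|}$ for all $\alpha$. The letter $c$ denotes varying elements of $\cS$, and an expression such as $c\partial$ stands for a finite sum of such terms.

Let $g_\mu,b_\mu$ be the mollifications of $g=(g^{ij})$ and $b$ at scale $1/\mu$, by a fixed even non-negative test function of integral one. Put
$$
L_\mu=-g_\mu^{ij}\partial_i\partial_j-b_\mu^j\partial_j,\qquad P_\mu=T^2+L_\mu,\qquad \dot L_\mu=\mu\partial_\mu L_\mu .
$$
The derivatives of $g_\mu$ of order at most $2$, and those of $b_\mu$ of order at most $1$, belong to $\cS$. Also $g-g_\mu=O(\mu^{-2})$, while $\nabla(g-g_\mu)$ and $b-b_\mu$ are $O(\mu^{-1})$. The $\mu$-derivative of the mollifier has vanishing moments of order $0$ and $1$. Therefore
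\begin{equation}\label{Ldot}
\dot L_\mu=\mu^{-2}c\,\partial\partial+\mu^{-1}c\,\partial=(h/\delta^2)\big(c\,(h\partial)\partial+c\,\partial\big),
\end{equation}
with coefficients independent of $t$.

For $\omega\in\Sigma_y$, let $(X(t),\xi(t))$ be the ray defined by
\begin{equation}\label{ham}
\dot X_k=g_\mu^{kj}(X)\xi_j,\qquad\dot\xi_k=-\tfrac12\partial_kg_\mu^{ij}(X)\xi_i\xi_j,\qquad g_\mu^{ij}(X)\xi_i\xi_j=1,
\end{equation}
where $X(0)=y$ and $\xi(0)$ is a positive multiple of $\omega$. Then $\xi(0)=\omega+O(\mu^{-2})$, and $\dot X,\ddot X,\xi,\dot\xi,\ddot\xi\in\cS$. Set
$$
z=x-X(t),\qquad\psi=\xi(t)\cdot z,\qquad\Psi=\psi/\delta^2,\qquad Z_j=\partial_j+\xi_j(t)T .
$$
Let $V$ denote any of the vector fields
$$
\mu^{-1}Z_j,\qquad \mu^{-1}z_jT=(z_j/\delta)hT,\qquad h\partial,
$$
and let $V^\alpha$ denote a product of $|\alpha|$ of them. We have $V\cS\subset\cS$ and $[V,\partial]=c\partial$. At each time define
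$$
[F]_k=\sum_{|\alpha|\leq k}\|V^\alpha F\|_2,\qquad
\tn F_k=[F]_k+\sum_{|\gamma|\leq k}\|\Psi(h\partial)^\gamma(hT)^2F\|_2 .
$$

\begin{prop}\label{energy}
Let $v$ be smooth, supported in $|x-y|<R_0$, and zero for $t\leq-2$. Then for every $k$,
$$
\sup_{t\leq t_*}\tn{\partial v(t)}_k\lesssim\int_{-2}^{t_*}\tn{P_\mu v(t)}_{k+2}\,dt .
$$
\end{prop}

\begin{proof}
We drop the subscript $\mu$ from $P,g,b$, and put $F=Pv$. Direct computation gives
\begin{align*}
[P,Z_l]&=2\dot\xi_lT^2+(\partial_lg^{ij})\partial_i\partial_j+c\partial
=\big(2\dot\xi_l+\partial_lg^{ij}(x)\xi_i\xi_j\big)T^2+c\,\partial Z_j+c\partial,\\
[P,z_lT]&=-2\dot X_lT^2-2g^{lj}\partial_jT+c\partial
=2\big(g^{lj}(x)\xi_j-\dot X_l\big)T^2+c\,\partial Z_j+c\partial .
\end{align*}
By \eqref{ham}, both coefficients of $T^2$ vanish at $x=X(t)$. By Taylor's formula they have the form $c\,z_j$. Thus $[P,V]=c\,\partial V'+c\partial$ for the first two kinds of fields. For $V=h\partial$ the same holds, with $V'$ also of the form $h\partial$. By induction,
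$$
PV^\alpha v=V^\alpha F+\sum_{|\beta|\leq|\alpha|}c\,\partial V^\beta v .
$$
The energy inequality for $P$ involves only the ellipticity, $\|g\|_{W^{1,\infty}}$ and $\|b\|_\infty$. With Gronwall's lemma and $[V,\partial]=c\partial$, it gives
\begin{equation}\label{step1}
\sup_t\,[\partial v]_k\lesssim\int[F]_k\,dt .
\end{equation}

We turn to the weight $\Psi$. Let $q=g^{ij}(x)\xi_i\xi_j$. Substituting $\partial_j=Z_j-\xi_jT$, we find
\begin{align*}
[P,\psi]T&=2(T\psi+q)T^2-2g^{ij}\xi_iZ_jT+c\partial,\\
P&=(1-q)T^2+2g^{ij}\xi_iZ_jT-g^{ij}Z_iZ_j+c\partial .
\end{align*}
Since $T\psi=\dot\xi\cdot z-1$, the coefficient of $T^2$ in the sum of these operators is $q-1+2\dot\xi\cdot z$. By \eqref{ham} and Taylor's formula, it has the form $c\,z_iz_j$. Hence
$$
[P,\psi]T=-P+\mu^2c\,VV'+c\partial .
$$
Apply this to $(h/\delta^2)hTv$, and use $\mu^2h^2=\delta^2$. We obtain
$$
P\big(\Psi(hT)^2v\big)=\Psi(hT)^2F-(h/\delta^2)hTF+\sum_{|\alpha|\leq2}c\,V^\alpha\partial v .
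$$
Now repeat the proof of \eqref{step1}, using only the fields $h\partial$. As $h\partial\Psi\in\cS$, we get
$$
\sup_t\sum_{|\gamma|\leq k}\big\|\partial(h\partial)^\gamma\big(\Psi(hT)^2v\big)\big\|_2\lesssim\int\big(\tn F_{k+1}+[\partial v]_{k+2}\big)\,dt .
$$
On the left, the terms in which a derivative falls on $\Psi$ are $\lesssim[\partial v]_{k+1}$. An application of \eqref{step1} finishes the proof.
\end{proof}

We apply this to waves issued from $y$. Put $N=2n$ and
$$
v^0(t,x)=(2\pi)^{-n}\int e^{i((x-y)\cdot\xi-t|\xi|_y)}(-ih|\xi|_y)^{-N-1}\phi(h|\xi|_y)\,d\xi .
$$
Thus $(hT)^{N+1}v^0$ is the kernel of $\phi(h\sqrt{L_y})e^{-it\sqrt{L_y}}$. Fix $\chi\in C^\infty(\R)$ with $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$, and let $\tilde\chi(\sigma)=\sigma\chi'(\sigma)$. Let $\zeta$ be the translate to $y$ of a fixed test function on $B(0,2)$ which equals $1$ on $B(0,1)$. Let $v_\mu$ and $w_\mu$ be the solutions, vanishing for $t\leq-2$, of
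\begin{align}
P_\mu v_\mu&=\zeta\,(T^2+L_y)\big(\chi(\mu t)v^0\big)=\zeta\big(2\mu\chi'(\mu t)T+\mu^2\chi''(\mu t)\big)v^0,\label{v}\\
P_\mu w_\mu&=-\dot L_\mu v_\mu+\tilde\chi(\mu t)(\zeta L_y-L_\mu\zeta)v^0 .\label{w}
\end{align}
They are smooth, also in $\mu$, and supported in $|x-y|<R_0$. Differentiating \eqref{v} in $\mu$ shows that $w_\mu=\mu\partial_\mu v_\mu-\zeta\tilde\chi(\mu t)v^0$. Consequently
\begin{equation}\label{tele}
v_{1/h}=v_{1/\sqrt h}+\int_{1/\sqrt h}^{1/h}w_\mu\,\frac{d\mu}\mu\qquad\text{for }t\geq0 .
\end{equation}

For the given $\mu$, let $\omega$ run over a maximal $\delta$-separated subset of $\Sigma_y$. It has $O(\delta^{1-n})$ elements. Take the usual partition of unity $\{\chi_\omega\}$, homogeneous of degree $0$, with $\chi_\omega$ supported where $|\xi/|\xi|_y-\omega|\leq2\delta$ and
\begin{equation}\label{symb}
|\partial_\xi^\alpha(\omega\cdot\partial_\xi)^l\chi_\omega|\lesssim\delta^{-|\alpha|}\qquad\text{for }|\xi|\approx1 .
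\end{equation}
Let $v_{\mu,\omega}$ and $w_{\mu,\omega}$ solve \eqref{v}--\eqref{w} with $v^0_\omega=\chi_\omega(D)v^0$ in place of $v^0$. Their sums over $\omega$ are $v_\mu$ and $w_\mu$.

\begin{prop}\label{plate}
Let $W=(1+|z|/\delta)^N+|\Psi|$ be formed with the ray of $\omega$, and let $A=h^{-n/2}\delta^{(n-1)/2}$. For $0\leq t\leq t_*$,
$$
\|W(hT)^{N+1}v_{\mu,\omega}(t)\|_2\lesssim A,\qquad
\|W(hT)^{N+1}w_{\mu,\omega}(t)\|_2\lesssim\frac h{\delta^2}A .
$$
\end{prop}

\begin{proof}
We first estimate the sources, so let $|t|\leq2/\mu$. Put $\psi^0=\omega\cdot(x-y)-t$. We claim that $\|Bv^0_\omega(t)\|_2\lesssim A$ for every product $B$ of the operators
\begin{equation}\label{ops}
\mu(x-y)_j,\qquad\mu^{-1}(\partial_j+\omega_jT),\qquad h\partial,\qquad\psi^0/h .
\end{equation}
Consider integrals $\int e^{i((x-y)\cdot\xi-t|\xi|_y)}a(\mu t,h\xi)\,d\xi$, where $a(\sigma,\xi)$ is a polynomial in $\sigma$ whose coefficients satisfy \eqref{symb} and are supported in $\{|\xi|\approx 1\}\cap\operatorname{supp}\chi_\omega$. Their $L^2$ norms are $\lesssim A$. The class is preserved by $h\partial$. The other three operators replace $a$, respectively, by
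$$
i\delta\partial_{\xi_j}a+\sigma(\partial_{\xi_j}|\xi|_y)a,\qquad
i\,\frac{\xi_j-\omega_j|\xi|_y}\delta\,a+\omega_j\partial_\sigma a,\qquad
i\omega\cdot\partial_\xi a+\sigma\,\frac{\omega\cdot\partial_\xi|\xi|_y-1}\delta\,a .
$$
Both numerators vanish on the half-line $\R_+\omega$, so these amplitudes are in the same class. The claim follows.

For $|t|\leq2/\mu$, the functions $\mu(X-y)$ and $\mu(\xi(t)-\omega)$ satisfy the bounds defining $\cS$. Since $\mu\delta\geq1$, each $V$ is a combination of products of the operators \eqref{ops} with coefficients in $\cS$. Furthermore $|\psi-\psi^0|\lesssim\mu^{-2}(1+\mu|x-y|)$, so that
$$
|\Psi|\lesssim|\psi^0|/h+1+\mu|x-y| .
$$
Hence $\tn{cBv^0_\omega}_k\lesssim A$ for all $k$. Finally, $g_\mu(x)-g(y)=\mu^{-1}\big(c\,\mu(x-y)_j+c\big)$, and so
\begin{equation}\label{source}
\tn{c\,(\zeta L_y-L_\mu\zeta)v^0_\omega}_k\lesssim\mu^{-1}h^{-2}A,\qquad|t|\leq2/\mu .
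\end{equation}

The source in \eqref{v} therefore has norm $\lesssim\mu A/h$, and it acts during a time $1/\mu$. Proposition \ref{energy} gives the first estimate below. A second application, with \eqref{Ldot} and \eqref{source}, gives the other:
\begin{equation}\label{vw}
\tn{\partial v_{\mu,\omega}}_k\lesssim A/h,\qquad\tn{\partial w_{\mu,\omega}}_k\lesssim(h/\delta^2)A/h .
\end{equation}
Since $[hT,z_j/\delta]\in\cS$, induction shows that $(z/\delta)^\alpha(hT)^N=\sum_{|\beta|\leq N}cV^\beta$ for $|\alpha|\leq N$. Thus $\|W(hT)^{N+1}v\|_2\lesssim h\tn{\partial v}_N$, and the proposition follows from \eqref{vw}.
\end{proof}

The next lemma provides one exceptional set for all the regularizations.

\begin{lemma}\label{exc}
Let $0\leq t\leq t_*$, $y_0\in\R^n$ and $0<r\leq1$. There is a set $E=E(t,y_0,r)$ with $|E|\lesssim r$ and the following property. Whenever $|y-y_0|\leq r$, $h\leq r$, $\sqrt h\leq\delta\leq1$ and $\omega\in\Sigma_y$, we have $W(t,x)\geq r/\delta^2$ for $x\notin E$.
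\end{lemma}

\begin{proof}
For $\omega_0$ in a maximal $\sqrt r$-separated subset of $\Sigma_{y_0}$, let $(X^0,\xi^0)$ solve \eqref{ham} for the coefficients $g$, with initial value $(y_0,\omega_0)$. Let $E$ be the union of the $O(r^{-(n-1)/2})$ plates
$$
\big\{x:|x-X^0(t)|\leq C\sqrt r,\ \ |\xi^0(t)\cdot(x-X^0(t))|\leq Cr\big\}.
$$
Then $|E|\lesssim r$. Given $\omega$, choose $\omega_0$ with $|\omega-\omega_0|\lesssim\sqrt r$. Since $\nabla g$ is Lipschitz and $\mu^{-1}\leq\sqrt r$, Gronwall's lemma gives $|X-X^0|+|\xi-\xi^0|\lesssim\sqrt r$. Polarization and Taylor's formula give
$$
2g_\mu^{ij}(X)\xi^0_i\xi_j=1+g^{ij}(X)\xi^0_i\xi^0_j+O(r)=2-2\dot\xi^0\cdot(X-X^0)+O(r).
$$
This says that $\frac d{dt}\big(\xi^0\cdot(X-X^0)\big)=O(r)$, so $\xi^0\cdot(X-X^0)=O(r)$. Hence, if $C$ is large, $E$ contains $\{x:|z|\leq\sqrt r,\ |\psi|\leq r\}$. Outside the latter set $W\geq r/\delta^2$.
\end{proof}

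\section{Proof of Theorem \ref{th1}}

Since $L$ is real, it suffices to consider $e^{-it\sqrt L}$ with $0\leq t\leq t_*$. We first show that, with $E$ as in Lemma \ref{exc},
\begin{equation}\label{key}
\int_{\R^n\setminus E}|K_{h,t}(x,y)|\,dx\lesssim h^{-(n-1)/2}(h/r)^{1/4},\qquad h\leq r\leq1,\quad|y-y_0|\leq r .
\end{equation}

\smallskip\noindent{\bf Step 1. Comparison with $v_{1/h}$.}
Take $\mu=1/h$, so that $\delta=1$ and there are boundedly many $\omega$. We have
$$
P_\mu\big(v_\mu-\zeta\chi(\mu t)v^0\big)=\chi(\mu t)(\zeta L_y-L_\mu\zeta)v^0 .
$$
Apply $(hT)^N$, and use \eqref{source} and the energy inequality on $[-2h,0]$. At $t=0$, all derivatives of $(1-\zeta)v^0$ decay in $L^2$ faster than any power of $h$. We obtain
$$
\|\partial(hT)^N(v_\mu-v^0)(0)\|_2\lesssim h^{-n/2}.
$$
Let $U(t)$ be the kernel of $(-ih\sqrt L)^{-1}\phi(h\sqrt L)e^{-it\sqrt L}$ with second variable $y$. Then $(T^2+L)U=0$ and $hTU=K_{h,t}(\cdot,y)$. Lemma \ref{freeze} gives $\|\partial(U-(hT)^Nv^0)(0)\|_2\lesssim h^{-n/2}$. For $t\geq0$, by \eqref{vw},
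$$
\|(T^2+L)(hT)^Nv_\mu\|_2=\|(L-L_\mu)(hT)^Nv_\mu\|_2\lesssim h^{-n/2}.
$$
The energy inequality for $T^2+L$ now yields
$$
\|K_{h,t}(\cdot,y)-(hT)^{N+1}v_{1/h}(t)\|_2\lesssim h^{1-n/2}.
$$
By the Cauchy--Schwarz inequality in $B(y,R_0)$, and Lemma \ref{far} outside it, the same bound holds in $L^1$. It is at most the right side of \eqref{key}.

\smallskip\noindent{\bf Step 2. Summation over the plates.}
Integrating first in the direction of $\xi(t)$, we find $\int W^{-3/2}dx\lesssim\delta^{n+1}$, because $N/2>n-1$. By Lemma \ref{exc},
$$
\|W^{-1}\|_{L^2(\R^n\setminus E)}\lesssim(\delta^2/r)^{1/4}\delta^{(n+1)/2}.
$$
Combine this with Proposition \ref{plate}, and sum over the $O(\delta^{1-n})$ directions $\omega$:
$$
\|(hT)^{N+1}v_\mu\|_{L^1(\R^n\setminus E)}+\frac{\delta^2}h\|(hT)^{N+1}w_\mu\|_{L^1(\R^n\setminus E)}\lesssim(\delta^2/r)^{1/4}\,\delta\,h^{-n/2}.
$$
By \eqref{tele}, the norm of $(hT)^{N+1}v_{1/h}$ in $L^1(\R^n\setminus E)$ is therefore at most a constant times
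$$
h^{-n/2}\Big((h/r)^{1/4}\sqrt h+\int_{\sqrt h}^1(\delta^2/r)^{1/4}\,\frac h\delta\,\frac{d\delta}\delta\Big)\lesssim h^{-(n-1)/2}(h/r)^{1/4}.
$$
This proves \eqref{key}. Taking $r=h$ and using the Cauchy--Schwarz inequality on $E$, we also get
\begin{equation}\label{L1}
\|\phi(h\sqrt L)e^{-it\sqrt L}\|_{1\to1}\lesssim h^{-(n-1)/2},\qquad h\leq1 .
\end{equation}

\smallskip\noindent{\bf Step 3. Atoms.}
For $\nu\in\R$, make a dyadic decomposition
$$
(1+\tau^2)^{-(n-1)/4+i\nu}e^{-it\tau}=F_0(\tau)+\sum_{h=2^{-k},\ k\geq0}h^{(n-1)/2}\phi_h(h\tau)e^{-it\tau},\qquad\tau\geq0 .
$$
Here $F_0\in C_c^\infty([0,\infty))$, and the $\phi_h$ are supported in $[1/2,2]$ and uniformly smooth. All bounds below are polynomial in $\nu$.

The dyadic piece of $F_0(\tau)-e^{-\tau^2}$ at $\tau\approx2^k$ is $O(2^{-|k|})$, together with its scaled derivatives. So $F_0(\sqrt L)$ is bounded on $L^1$ by Lemma \ref{far}. Let $S=\sum_hS_h$ be the operator given by the remaining terms, and let $a$ be an atom on $B(y_0,r)$.

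\emph{Case 1: $r\geq1$.} On $B(y_0,r+R_0)$, use the Cauchy--Schwarz inequality and $\|Sa\|_2\lesssim r^{-n/2}$. Outside this ball, Lemma \ref{far} bounds the $L^1$ norm of $S_ha$ by $Ch$. Hence $\|Sa\|_1\lesssim1$.

\emph{Case 2: $r<1$.} Lemma \ref{far} and the spectral theorem give
$$
\|Sa\|_{L^1(E)}\lesssim r^{1/2}\sum_hh^{(n-1)/2}\min(h^{-n/2},r^{-n/2})\lesssim1 .
$$
By \eqref{key}, $\sum_{h\leq r}\|S_ha\|_{L^1(\R^n\setminus E)}\lesssim\sum_{h\leq r}(h/r)^{1/4}\lesssim1$. For $h>r$, apply \eqref{L1} to the multiplier $\phi_h(\tau)e^{\tau^2}$, and then \eqref{atom}. This gives $\|S_ha\|_1\lesssim\|e^{-h^2L}a\|_1\lesssim(r/h)^{\epsilon_0}$, which is summable. Again $\|Sa\|_1\lesssim1$.

An $L^2$-bounded operator which maps these atoms to a bounded subset of $L^1$ is bounded from the Hardy space to $L^1$ \cite{MSV}. This proves the first assertion, also with the factor $(I+L)^{i\nu}$. Analytic interpolation between $H^1\to L^1$ and $L^2\to L^2$ \cite{FS}, applied to
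$$
f\mapsto e^{w^2}(I+L)^{-w(n-1)/4}e^{-it\sqrt L}(f/\rho),\qquad0\leq\operatorname{Re}w\leq1,
$$
gives \eqref{main} for $1<p\leq2$. Duality gives the remaining $p$. \qed

\section{Rippled mirrors and lenses: proof of Theorem \ref{th2}}

The notation of Sections 2--4 is no longer in use. Points are written $(x,y,z)\in\R\times\R\times\R^{n-2}$, and $z$ is omitted if $n=2$. Fix an integer $m\geq5$ and put
$$
K=m^2,\qquad\varepsilon=2^{-m-1}/(K+2),\qquad\theta=M^{-m},\qquad Y=y/\theta,
$$
where $M$ is large. We shall choose a small $\kappa>0$ depending on $m$, and then a small $\eta>0$ depending on $m$ and $\kappa$. Implicit constants may depend on $n,m,\kappa,\eta$, but not on $M$, and $o(1)$ refers to $M\to\infty$. The exponents $C_0$ and $C_1$ below do not depend on $m$.

Let $\beta$ be smooth and $1$-periodic, with $|\beta|,|\beta'|\leq1$ and $\beta(u)=u^2/2$ for $|u|\leq\frac12-\eta$. We describe two planar configurations, each with $K$ obstacles and a family of rays indexed by $|\sigma|<\kappa$. In dimension $n$ we take the product with $\R^{n-2}$. The \emph{slope} of a ray is $q=dY/dx$.

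\subsection{The rays}

\emph{Mirrors.} Let $0\leq\zeta\leq1$ be smooth, equal to $1$ within distance $1/8$ of $\{1,\dots,K\}$, and zero at distance $\geq1/4$ from this set. Consider the Euclidean region
$$
Y>B(x),\qquad B(x)=\zeta(x)\big(1+x^2/2-\kappa M^{-1}\beta(Mx)\big).
$$
The rays are the billiard trajectories which leave $(x,Y)=(0,1)$ with slope $\frac12+\sigma$. The law of reflection reads $q_+=2B'-q_-+O(\theta^2)$, where the error is $O(\theta^2)$ in every $C^k$ as a function of $(B',q_-)$.

Let the \emph{central line} be the polygon through the points $(j,1+j^2/2)$, $0\leq j\leq K+1$. It lies above $B$ by at least $1/25$ when $x$ is at distance $\geq1/8$ from $\{1,\dots,K\}$. For $|x-j|\leq1/8$ its slopes $j\mp\frac12$ differ from $B'$ by at least $1/3$. By induction on $j$, if $\kappa$ is small, each ray is reflected exactly once near each $x=j$, transversally, at an abscissa $x_j=j+O(\kappa)$, and leaves with slope $j+\frac12+O(\kappa)$. These constants depend only on $K$. There are no other reflections, and $Y\geq1$ along the ray. Put $u_j=Mx_j$.

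\emph{Lenses.} Let $\zeta_0\geq0$ be a test function on $(-1,1)$ of integral $1$, and let $\zeta_1$ be a test function equal to $1$ on $[-1,1]$. Consider the metric
$$
e^{2\Phi}(dx^2+dy^2),\qquad\Phi=\theta^2\kappa M\beta(MY)\zeta_1(Y)\sum_{j=1}^K\zeta_0\big(M^2(x-j)\big).
$$
The rays are the geodesics which leave the origin with slope $\sigma$. They satisfy $y''=(1+y'^2)(\Phi_y-y'\Phi_x)$. In the $j$-th lens, in the variables $X=M^2(x-j)$ and $u=MY$, this becomes
$$
\frac{du}{dX}=\frac qM,\qquad\frac{dq}{dX}=\kappa(1+\theta^2q^2)\big(\beta'(u)\zeta_0(X)-\theta^2Mq\beta(u)\zeta_0'(X)\big).
$$
So the flow from $-1$ to $X\in[-1,1]$ is
\begin{equation}\label{kick}
(u,q)\mapsto\Big(u,\ q+\kappa\beta'(u)\int_{-1}^X\zeta_0\Big)+O(1/M)\quad\text{in every }C^k .
\end{equation}
Thus $Y,q=O(\kappa)$ for $x\leq K+1$, with constants depending only on $K$. The central line is now $Y=0$. Put $x_j=j-M^{-2}$, and let $u_j$ be the value of $MY$ at $x_j$.

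\smallskip
In both cases the rays are graphs $Y=Y(x,\sigma)$, and each $u_j(\sigma)$ ranges in an interval of length at most $M/2$. Let $q_j(\sigma)$ be the slope after the $j$-th obstacle, let $q_0$ be the initial slope, and put $x_{K+1}=2/\varepsilon$. For $w\in\Z^j$ define
$$
I_w=\big\{|\sigma|<\kappa:\ |u_i(\sigma)-w_i|<\tfrac12-\eta\ \text{ for }1\leq i\leq j\big\},\qquad G_j=\bigcup_{w\in\Z^j}I_w,
$$
and let $G_0=(-\kappa,\kappa)$. If $I_w\neq\emptyset$, each $w_i$ lies in a fixed set of at most $M$ integers. The \emph{$j$-th stage} is the range $|x-j|\leq3/4$, extended down to $x=0$ if $j=1$ and up to $x=2/\varepsilon$ if $j=K$.

\begin{lemma}\label{rays}
Let $1\leq j\leq K$ and let $M$ be large.
\begin{itemize}
\item[(i)] On $G_{j-1}$ we have $|u_j'|\approx M^j$. On $G_j$ we have $|q_j'|\approx M^j$ and
$$
|\partial_\sigma Y(x,\sigma)|\approx M^{j-1}+M^j(x-x_j),\qquad x_j<x<x_{j+1}.
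$$
These constants do not depend on $\eta$. Each $I_w$ is an interval.
\item[(ii)] Let $D=M^{-j}\partial_\sigma$. Then $D^ku_j=O(1)$ for $k\geq1$. On the $j$-th stage, on either side of the reflection, $D^k\partial_x^lY=O(M^{2l})$ for $k,l\geq0$.
\item[(iii)] Let $w,\tilde w\in\Z^j$ with $w_i\neq\tilde w_i$. If the rays $\sigma\in I_w$ and $\tilde\sigma\in I_{\tilde w}$ meet at a point of the $j$-th stage with $x>j+\frac14$, then $|q_j(\sigma)-q_j(\tilde\sigma)|\gtrsim M^{i-j-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Before the first obstacle, $\partial_\sigma Y=x$ and $q_0'=1$. Assume inductively that $|\partial_\sigma Y(x_j-,\sigma)|\approx|q_{j-1}'|\approx M^{j-1}$ on $G_{j-1}$.

For a mirror, $x_j'=\partial_\sigma Y(x_j-,\sigma)/(B'-q_{j-1})$, which gives $|u_j'|\approx M^j$. On $G_j$ we have $B''(x_j)=1-\kappa M$, so $q_j'=-(2+o(1))\kappa Mx_j'$. After the reflection,
$$
\partial_\sigma Y=(B'(x_j)-q_j)x_j'+q_j'\,(x-x_j).
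$$
Since $B'(x_j)-q_j$ is close to $-\frac12$, the two terms have the same sign, and the estimate follows.

For a lens, $u_j'=M\partial_\sigma Y(x_j,\sigma)$. By \eqref{kick}, $\partial_\sigma Y$ changes by a factor $1+o(1)$ inside the lens, and $q_j'=(\kappa+o(1))u_j'$ on $G_j$. So $q_j'$ has the sign of $\partial_\sigma Y$, and the estimate follows again.

In both cases $u_j$ is monotone on each interval contained in $G_{j-1}$. By induction, the $I_w$ are intervals.

(ii) By induction, the height and the slope of the incoming ray have $D$-derivatives of size $O(1/M)$, in every order $k\geq1$. For a lens, apply \eqref{kick} and the differential equation. For a mirror, $u_j$ solves
$$
MY_{\rm in}(u/M,\sigma)-MB(u/M)=0,
$$
where $Y_{\rm in}$ is the incoming line. As a function of $(u,M^j\sigma)$, the left side has bounded derivatives of all positive orders, and its $u$-derivative is bounded away from zero. So $D^ku_j=O(1)$. The law of reflection, with $B'=u_j/M-\kappa\beta'(u_j)$, gives the bounds for the outgoing line.

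(iii) Call the pair $(Y,q)$ at $x=l+\frac12$ the $l$-th state. For small $\kappa$, these states lie in a fixed disc around the state of the central line, on which the passage backwards through the $l$-th obstacle is defined and smooth. On this disc, $u_l$ and the $(l-1)$-st state are $O(M)$-Lipschitz functions of the $l$-th state. This follows from transversality and $B''=O(M)$, or from \eqref{kick}. The $j$-th states of the two rays differ by $O(|q_j(\sigma)-q_j(\tilde\sigma)|)$. Hence
$$
2\eta\leq|u_i(\sigma)-u_i(\tilde\sigma)|\lesssim M^{j-i+1}|q_j(\sigma)-q_j(\tilde\sigma)|.\qedhere
$$
\end{proof}

Let $r$ be the length along a ray from the source. Then $r=x+o(1)$ for $x\leq2/\varepsilon$. Gauss's lemma, which remains valid after reflections, shows that in the coordinates $(r,\sigma,z)$ the metric is
$$
dr^2+J^2d\sigma^2+dz^2,\qquad J=e^{\Phi}\,\theta\,|\partial_\sigma Y|\,(1+\theta^2q^2)^{-1/2}.
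$$
For mirrors $\Phi=0$, and $J$ is continuous across each reflection because the angles of incidence and reflection agree.

By Lemma \ref{rays}(i), $Y(x,\cdot)$ is strictly monotone on $I_w$, $w\in\Z^j$, throughout the $j$-th stage, provided that incident and reflected rays are taken separately. So the $j$-th stage consists of at most $2M^j$ \emph{sheets}, on each of which $(r,\sigma,z)$ are genuine coordinates.

\subsection{Geometric optics}

Take a real $A_0\in C_c^\infty(-\kappa,\kappa)$ with $\|A_0\|_2=1$. Let $0\leq\chi\leq1$ be smooth and $1$-periodic, equal to $1$ for $|u|\leq\frac12-3\eta$ and to $0$ for $\frac12-2\eta\leq|u|\leq\frac12$. Put $A_j=A_{j-1}\chi(u_j)$, which is supported in $G_j$. By Lemma \ref{rays}(i), the subset of $G_{j-1}$ where $\chi(u_j)\neq1$ has measure at most $CM^{j-1}\cdot\eta M\cdot M^{-j}=C\eta$, with $C$ independent of $\eta$. We fix $\eta$ so that
\begin{equation}\label{loss}
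\sum_{j=1}^K\|A_j-A_{j-1}\|_2\leq\frac1{10}.
\end{equation}

Let $R=(r^2+|z|^2)^{1/2}$. Let $\Theta$ be a nonzero real test function on $\{|z|<1/(4K)\}$, with $\Theta=1$ if $n=2$. On the $j$-th stage set
$$
a_j=\pm J^{-1/2}R^{-(n-2)/2}A_j(\sigma)\Theta(z/r),
$$
where the sign starts as $+$ and changes at every reflection. Since $|\nabla R|=1$ and $\Delta R=(n-2)/R+rJ_r/(RJ)$, we have $2\nabla R\cdot\nabla a_j+a_j\Delta R=0$. Moreover, on each sheet,
\begin{equation}\label{amp}
|\nabla^ka_j|\lesssim\theta^{-C_0}r^{-k}J^{-1/2}R^{-(n-2)/2},\qquad k=1,2,
\end{equation}
with an absolute constant $C_0\geq1$.

To see \eqref{amp}, first let $x\geq1/4$. By Lemma \ref{rays}, $|DY|$ and $J/(\theta M^j)$ are $\gtrsim1/M$. The derivatives of order at most two of $Y$, $J/(\theta M^j)$ and $A_j$, in the variables $(x,M^j\sigma)$, are bounded by a fixed power of $M$. By the inverse function theorem, the same is true in the variables $(x,Y)$. It is also true of the derivatives of $r$, whose Euclidean gradient is $e^\Phi(1,\theta q)/(1+\theta^2q^2)^{1/2}$. Now use $\partial_y=\theta^{-1}\partial_Y$ and $M\leq\theta^{-1}$. For $x\leq1/4$, $(r,\sigma)$ are Euclidean polar coordinates with a rescaled angle. There, derivatives of every order cost at most a factor $CM/(\theta r)$ each.

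Given $t\in[2^{-m},1]$, put
$$
h=M^{-K}\theta^{C_0+3},\qquad\tau_0=h\theta^{-C_0-1},\qquad\tau_j=j+\tfrac12\ \ (1\leq j<K),\qquad\tau_K=\tau_0+t/\varepsilon .
$$
For $\tau\in[\tau_{j-1},\tau_j]$ define
$$
v_j(\tau)=\sum_{\text{sheets}}h^{1/2}a_j\,F\big((R-\tau)/h\big).
$$
Here $F\in C_c^\infty(-1,1)$ is real. It is normalized so that
$$
h^{-1/2}R^{-(n-2)/2}\Theta(z/r)F'\big((R-\tau)/h\big)
$$
has norm $1$ in $L^2(dr\,dz)$. By polar coordinates, this norm does not depend on $h$ or on $\tau>h$.

The function $v_j$ is supported in the $j$-th stage and is smooth up to the boundary. It vanishes on the mirrors, where the incident and reflected terms cancel. At time $\tau_j$, $j\geq1$, its support lies in $x>j+\frac14$.

On each sheet, $\partial_\tau^2-\Delta$ applied to the summand equals $-h^{1/2}F\,\Delta a_j$. The volume element is $J\,dr\,d\sigma\,dz$, and each point lies on at most $2M^j$ sheets. So \eqref{amp} gives $\|(\partial_\tau^2-\Delta)v_j\|_2\lesssim M^{j/2}\theta^{-C_0}h\tau^{-2}$, and therefore
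\begin{equation}\label{wkb}
\sum_{j=1}^K\int_{\tau_{j-1}}^{\tau_j}\|(\partial_\tau^2-\Delta)v_j\|_2\,d\tau\lesssim M^{1/2}\theta+M^{K/2}\theta^{-C_0}h=o(1).
\end{equation}

For $w\in\Z^j$, let $S_w$ be the set of points with coordinates $\sigma\in I_w$, $|R-\tau_j|<h$ and $|z|<r/(4K)$. There $J\approx\theta M^j$. Hence, at time $\tau_j$, the part of $v_j$ or of $v_{j+1}$ coming from $\sigma\in I_w$ is supported in $S_w$, and its first derivatives in space and time are
\begin{equation}\label{size}
O\big((h\theta M^j)^{-1/2}\big).
\end{equation}
The next lemma shows that these parts hardly overlap.

\begin{lemma}\label{cordoba}
For $1\leq j\leq K$ we have $\displaystyle(h\theta M^j)^{-1}\sum_{w\neq\tilde w}|S_w\cap S_{\tilde w}|=o(1)$.
\end{lemma}

\begin{proof}
In the part $x>j+\frac14$ of the $j$-th stage, the rays with $\sigma\in I_w$ sweep out a convex trapezoid. On it $r$ is a function $r_w(x,y)$, with $\nabla r_w=(\cos\alpha_w,\sin\alpha_w)$ and $\tan\alpha_w=\theta q_j$. Let $i$ be the last index with $w_i\neq\tilde w_i$. By Lemma \ref{rays}(iii), on the intersection of the two trapezoids $\alpha_w-\alpha_{\tilde w}$ has constant sign and modulus $\gtrsim\theta M^{i-j-1}$.

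The map $(r_w,r_{\tilde w})$ is injective on this convex set. Indeed, $r_w$ is strictly monotone along segments with $|dx|\geq|dy|$, and $r_w-r_{\tilde w}$ is strictly monotone along all other segments. The Jacobian of the map has modulus $|\sin(\alpha_w-\alpha_{\tilde w})|$. For fixed $z$, both $r_w$ and $r_{\tilde w}$ are confined to an interval of length $O(h)$. Therefore
$$
|S_w\cap S_{\tilde w}|\lesssim h^2\theta^{-1}M^{j+1-i}.
$$
At most $M^{j+i}$ pairs have a given $i$. So the quantity in the lemma is $\lesssim M^{j+1}h\theta^{-2}\leq M\theta^{C_0+1}$, which tends to $0$.
\end{proof}

Now let $L$ be the Dirichlet Laplacian of any domain, or the Laplace--Beltrami operator of any uniformly elliptic metric, which agrees with our configuration near the supports of the $v_j$. Let $\mathbf u$ solve $\partial_\tau^2\mathbf u+L\mathbf u=0$ with the Cauchy data $(f_0,f_1)$ of $v_1$ at time $\tau_0$. These data do not depend on $t$. Write $\|v\|_{\mathcal E}^2=\|\partial_\tau v\|_2^2+\|\nabla v\|_2^2$.

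Expand the square of $\|(v_{j+1}-v_j)(\tau_j)\|_{\mathcal E}$ as a sum over pairs $w,\tilde w\in\Z^j$. The terms with $w\neq\tilde w$ contribute $o(1)$, by \eqref{size} and Lemma \ref{cordoba}. In the other terms, the derivatives of the amplitude contribute $O(h\theta^{-C_0})$. Thus
$$
\|(v_{j+1}-v_j)(\tau_j)\|_{\mathcal E}^2=2\|A_{j+1}-A_j\|_2^2+o(1),\qquad1\leq j<K .
$$
Conservation of energy, \eqref{loss} and \eqref{wkb} give $\|(\mathbf u-v_K)(\tau_K)\|_{\mathcal E}\leq1/5$ for large $M$.

Let $\varphi$ be the restriction of $\partial_\tau v_K(\tau_K)$ to the set of points lying in exactly one $S_w$, $w\in\Z^K$. By \eqref{size} and Lemma \ref{cordoba},
$$
\|\varphi\|_2^2=\|A_K\|_2^2+o(1),\qquad\|\varphi\|_\infty\lesssim\theta^{-(C_0+4)/2}.
$$
In particular $\|\varphi\|_2\geq4/5$, and so $\langle\partial_\tau\mathbf u(\tau_K),\varphi\rangle\geq\frac45\cdot\frac35$. H\"older's inequality gives
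\begin{equation}\label{final}
\|\partial_\tau\mathbf u(\tau_K)\|_p\gtrsim\theta^{(C_0+4)/2},\qquad1\leq p\leq2,
\end{equation}
uniformly in $p$ and in $t\in[2^{-m},1]$.

The data $f_0,f_1$ are test functions in the ball of radius $2\tau_0$ about the source. This ball is flat and does not meet the boundary. Since $M/(\theta\tau_0)\leq1/h$, each derivative of the data costs at most $C/h$. By H\"older's inequality on the ball,
\begin{equation}\label{data}
h^{-1}\|L^kf_0\|_p+\|L^kf_1\|_p\lesssim h^{-2k}\tau_0^{\,n(1/p-1/2)},\qquad1\leq p\leq2,\quad0\leq k\leq n+1 .
\end{equation}

\subsection{Conclusion of the proof}

Shrink the $m$-th configuration by the factor $\varepsilon$, and choose $M=M_m\geq m$ successively for $m=5,6,\dots$.

For (a), translate the shrunken mirrors by $-2^{-m}$ in $x$. They form the graph of
$$
b_m(x)=\varepsilon\theta B\big((x+2^{-m})/\varepsilon\big),\qquad\operatorname{supp}b_m\subset(-2^{-m},-2^{-m-1}).
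$$
We have $\|b_m\|_{C^m}\lesssim\theta M^{m-1}=1/M$. Choose $M_m$ so large that this norm is at most $2^{-m}$, and at most half of every earlier value of $\varepsilon\theta$. Then $b=\sum_mb_m\in C_c^\infty(\R)$. The rays of the $m$-th configuration move to the right at height at least $\varepsilon\theta$, so they pass above all later mirrors. Let $\Omega$ be a bounded smooth domain which coincides with $\{y>b(x)\}$ in the ball of radius $3$ about the origin. This ball contains the rescaled supports of all the $v_j$.

For (b), place the source of the shrunken lenses at $(0,2^{-m})$, and let $\Phi_m$ be the resulting function. Since $|\partial^\alpha\Phi_m|\lesssim\theta^2M(M/\theta)^{|\alpha|}$, we have
$$
\|\Phi_m\|_{C^{2-4/m}}\lesssim\theta^{4/m}M^3=1/M .
$$
Choose $M_m$ so large that this norm is at most $2^{-m}$, and that $\operatorname{supp}\Phi_m$ and the rays, up to $x=2$, lie in the strip $|y-2^{-m}|<2^{-m-2}$. These strips are disjoint. The metric $\exp(2\sum_m\Phi_m)(dx^2+dy^2)+dz^2$ has the regularity stated in the theorem.

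In either case, \eqref{final} and \eqref{data} apply to the resulting operator $L$ after rescaling. We also require $M_m$ to be so large that their constants, and the powers of $\varepsilon$, are absorbed by one more factor $\theta^{-1}$. Thus there is $C_1=C_1(n)$ with the following property. For every $m$ there are test functions $f_0,f_1$ such that, for $1\leq p\leq2$, $2^{-m}\leq t\leq1$ and $0\leq k\leq n+1$,
\begin{align}
\big\|\cos(t\sqrt L)f_1-\sin(t\sqrt L)\sqrt Lf_0\big\|_p&\geq\theta^{C_1},\label{one}\\
h^{-1}\|L^kf_0\|_p+\|L^kf_1\|_p&\leq\theta^{-C_1}h^{n(1/p-1/2)-2k}.\label{two}
\end{align}
Here $h\leq M_m^{-m^2}=\theta^m$, and $\theta\to0$ as $m\to\infty$.

Suppose that \eqref{main} holds for some $t,p,s$ as in the theorem. By complex conjugation it holds for both $t$ and $-t$, so we may take $t>0$. By duality we may assume $p<2$. Since $e^{-\tau L}$ is a contraction semigroup on $L^p$, we may also assume $s\geq0$. The left side of \eqref{one} is then at most
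$$
C\big(\|(I+L)^{s/2}f_1\|_p+\|\sqrt L(I+L)^{s/2}f_0\|_p\big).
$$
For a contraction semigroup $e^{-\tau H}$ we have the moment inequality
$$
\|H^af\|\leq C\|f\|^{1-a/k}\|H^kf\|^{a/k},\qquad 0\leq a\leq k.
$$
Apply it with $H=L$ and $H=I+L$, and use \eqref{two}. For all large $m$ we obtain
$$
\theta^{2C_1}\leq C\,h^{n(1/p-1/2)-s}\leq C\,\theta^{m(n(1/p-1/2)-s)},
$$
with $C$ independent of $m$. Since $s<n(1/p-1/2)$, this is false when $m$ is large. \qed

\end{document}
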